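\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\jpn}{\langle\nabla\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\let\Re\undefined\DeclareMathOperator{\Re}{Re}
\let\Im\undefined\DeclareMathOperator{\Im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[The cubic Klein--Gordon equation below the energy space]{Scattering below the energy space for the cubic Klein--Gordon equation in two space dimensions}
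\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions to the defocusing equation
$$u_{tt}-\Delta u+u+u^3=0$$
in two space dimensions are global, obey $L^4_{t,x}$ bounds, and scatter for all real-valued data in $H^s_x\times H^{s-1}_x$ with $s>\frac12$. The case $s=1$ is due to Killip, Stovall, and Visan. For $s<\frac12$ the spacetime bound is false. The endpoint $s=\frac12$ remains open, but we reach it up to a weight that grows more slowly than any power of the frequency.

The main new tool is an interaction Morawetz inequality for the Klein--Gordon equation with polynomial constants.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the defocusing cubic Klein--Gordon equation
\begin{equation}\label{nlkg}
u_{tt}-\Delta u+u+u^3=0,\qquad u:\R\times\R^2\to\R.
\end{equation}
In terms of $v:=u+i\jpn^{-1}u_t$, it reads
\begin{equation}\label{nlkg1}
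(i\partial_t-\jpn)v=\jpn^{-1}u^3,\qquad u=\Re v,
\end{equation}
and $\|v\|_{H^s_x}$ is the norm of $(u,u_t)$ in $H^s_x\times H^{s-1}_x$. When $s\geq1$, the flow conserves the energy
$$
E(u):=\int_{\R^2}\tfrac12u_t^2+\tfrac12|\nabla u|^2+\tfrac12u^2+\tfrac14u^4\,dx.
$$

\begin{definition}[Solution]
A \emph{solution} on an interval $I$ is a function $v\in C(I;H^{1/2}_x)$ obeying the Duhamel formula for \eqref{nlkg1}. We also call $u=\Re v$ a solution. A global solution \emph{scatters in $H^s_x$} if $e^{it\jpn}v(t)$ converges in $H^s_x$ as $t\to\pm\infty$. It is \emph{smooth} if $v(0)\in H^\infty_x$.
\end{definition}

Killip, Stovall, and Visan \cite[Theorem~1.4]{KSV} deduced spacetime bounds in the energy space from the corresponding bounds for the cubic Schr\"odinger equation, which are due to Dodson \cite{Dodson2D}. In the defocusing case their result is the following.

\begin{theorem}[\cite{KSV,Dodson2D}]\label{T:KSV}
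For each $E>0$ there is $C_{\rm en}(E)<\infty$ such that all data $v(0)\in H^1_x$ of energy at most $E$ lead to a global solution with $\|u\|_{L^4_{t,x}(\R\times\R^2)}\leq C_{\rm en}(E)$.
\end{theorem}

This conclusion does not involve the energy space. The $L^4_{t,x}$ norm is Lorentz invariant, and the Sobolev norm of free waves with the same invariance is $H^{1/2}_x$. The Strichartz inequality and the small-data theory also live at this regularity. It is therefore natural to aim for the following.

\begin{conjecture}\label{Conj}
All data $v(0)\in H^{1/2}_x$ lead to a global solution with $u\in L^4_{t,x}(\R\times\R^2)$.
\end{conjecture}

Our main theorem covers every regularity above this one. No smallness, symmetry, or decay is assumed.

\begin{theorem}[Spacetime bounds]\label{T:main}
Let $s>\frac12$ and $\|v(0)\|_{H^s_x}\leq A$. Then \eqref{nlkg} has a unique global solution with these data. It belongs to $C(\R;H^s_x)$, scatters in $H^s_x$, and obeys
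\begin{equation}\label{E:main}
\|v\|_{L^\infty_tH^s_x}+\|u\|_{L^4_{t,x}}\leq C(s,A).
\end{equation}
Moreover, there is an exponent $\kappa(s)$ such that
\begin{equation}\label{E:poly}
\|v\|_{L^\infty_tH^{1/2}_x}+\|u\|_{L^6_{t,x}}\lesssim_s(1+A)^{\kappa(s)}.
\end{equation}
\end{theorem}

We do not prove Conjecture~\ref{Conj}. However, we miss it by less than any power of the frequency.

\begin{theorem}[Near the endpoint]\label{T:endpoint}
There is an absolute constant $a$ with the following property. If
$$
\int_{\R^2}\jp\xi\,e^{a\sqrt{\log\jp\xi}}\,|\hat v(0,\xi)|^2\,d\xi\leq A^2,
$$
then \eqref{nlkg} has a unique global solution with these data. It scatters in $H^{1/2}_x$ and obeys $\|v\|_{L^\infty_tH^{1/2}_x}+\|u\|_{L^4_{t,x}}\leq C(A)$.
\end{theorem}

The number $\frac12$ cannot be lowered, even for small data.

\begin{theorem}[Failure below $H^{1/2}_x$]\label{T:fail}
Let $s<\frac12$. There are smooth solutions with $\|v_n(0)\|_{H^s_x}\to0$ and $\|u_n\|_{L^4_{t,x}}\to\infty$.
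\end{theorem}

We now compare these results with earlier work. Theorem~\ref{T:KSV} was extended to the mass-critical equation in higher dimensions by Cheng, Guo, and Masaki \cite{CGM}, again in the energy space. The focusing half of \cite{KSV}, whose threshold is stated in terms of the energy, became unconditional through \cite{DodsonFoc}; we do not discuss it here. For rough data, global existence is far better understood than scattering. For example, Roy \cite{RoyTorus} proved global existence for the cubic wave equation on $\mathbb T^2$ when $s>\frac25$.

The closest scattering results concern Klein--Gordon equations in three dimensions with powers $3<p<5$. Roy \cite{RoyRadial} treated radial data with $s$ near $1$. Kwon and Roy \cite{KwonRoy} treated general data, but their range of $s$ shrinks to $\{1\}$ as the data grow, because the available spacetime bounds are of tower type. For \eqref{nlkg} the function $C_{\rm en}$ comes from a compactness argument and is not quantitative at all. We know of no previous scattering theorem for general large data with $s<1$, and \eqref{E:poly} appears to be new even when $s=1$.

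For Schr\"odinger equations, quantitative bounds come from interaction Morawetz inequalities \cite{CKSTT,CGT,PV}. Recently, Su and Zhao \cite{SuZhao} used a directional interaction estimate and an induction on frequency to prove scattering for the three-dimensional cubic NLS for all $s>\frac12$. Analogues for wave equations have been hard to find, apart from the Glimm-type estimate in one dimension; see \cite{TaoSurvey}. Localized interaction functionals for the energy-critical wave equation appear in \cite{DodsonWave,DodsonLooi}.

\subsection{Outline of the proof}
As in the Fourier truncation method \cite{Bourgain} and the $I$-method \cite{CKSTT}, we follow the energy of the part of $u$ at frequencies $\lesssim N$. For $H^s_x$ data it is initially $O(N^{2-2s})$, which is much less than $N$ exactly when $s>\frac12$. Its total variation is $O(NB_N)$, where $B_N$ is a bilinear spacetime integral that involves the frequencies above $N$. So we must show that $B_N$ is small.

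In Section~\ref{S:flux} we use the energy flux through null planes to show that waves of frequency much larger than the energy interact only weakly with the lower frequencies. This gives a recursion $B_{KL}\lesssim\delta^{1/2}B_L+\delta^{3/2}$, with $K$ fixed and $\delta$ small. The use of bilinear interaction estimates within an induction on frequency is modelled on the long-time Strichartz estimates of Dodson \cite{Dodson2D}.

The recursion needs a quantitative starting value, which Theorem~\ref{T:KSV} cannot supply. We obtain one from the interaction Morawetz inequality of Section~\ref{S:Mor}. Integrating the stress-energy tensor along a spacelike direction gives a one-dimensional system, whose determinant is controlled by the Glimm functional. (Projection onto a line follows \cite{PV}; for determinants of divergence-free tensors, see \cite{Serre}.) This determinant contains a term with no sign. We average over directions and examine that term in the local rest frame of the solution, where it turns out to be positive up to errors that can be absorbed. In Section~\ref{S:base} we convert the inequality into a bound $B_{N_0}\leq N^C$ with $N_0$ somewhat below $N$.

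In Section~\ref{S:proof} we iterate the recursion from $N_0$ to $N$. The accumulated gain beats the loss $N^C$ once $\delta\leq e^{-a_0\sqrt{\log N}}$; this is why we stop just short of the endpoint. Theorem~\ref{T:KSV} is then applied to the low frequencies. Theorem~\ref{T:fail} is proved in Section~\ref{S:fail}.

\subsection{Notations}
We write $\Box=\partial_t^2-\Delta$ and use $\partial$ for the spacetime gradient. Spacetime points and frequencies are $X=(t,x)$ and $k=(\tau,\xi)$. The norm $\|\cdot\|_p$ is that of $L^p_{t,x}$ on the time interval under discussion. The multiplier $P_{\leq L}$ has symbol $\phi(\xi/L)$, where $0\leq\phi\leq1$ is smooth, radial, equal to $1$ for $|\xi|\leq1$, and zero for $|\xi|\geq2$. We set $P_{>L}=1-P_{\leq L}$ and $f_{>L}=P_{>L}f$. The parameters $L,M,N$ are dyadic and at least $1$.

\section{Basic tools}

\subsection{Strichartz inequalities and local theory}
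Let
$$
\|g\|_{S(I)}:=\|g\|_{L^\infty_tH^{1/2}_x(I\times\R^2)}+\|g\|_{L^4_{t,x}(I\times\R^2)}+\|g\|_{L^6_{t,x}(I\times\R^2)}.
$$
Strichartz \cite{Strichartz} proved that $\|e^{-it\jpn}f\|_{S(\R)}\lesssim\|f\|_{H^{1/2}_x}$.

\begin{lemma}[Strichartz inequality]\label{L:Str}
Let $P$ be a multiplier with real symbol bounded by $1$, and let $W$ be a real function on $I\times\R^2$ such that
\begin{equation}\label{E:Whyp}
\|W\,Pe^{-it\jpn}f\|_2\leq\theta\|f\|_{H^{1/2}_x}\quad\text{for all }f.
\end{equation}
If $(i\partial_t-\jpn)g=\jpn^{-1}P(H+WG)$ and $t_0\in I$, then
$$
\|g\|_{S(I)}\lesssim\|g(t_0)\|_{H^{1/2}_x}+\|H\|_{4/3}+\theta\|G\|_2.
$$
If also $G=0$ and $g(t_0)=0$, then $\|Wg\|_2\lesssim\theta\|H\|_{4/3}$. The implicit constants are absolute.
\end{lemma}

\begin{proof}
By duality, $\int_Je^{it\jpn}\jpn^{-1}P(H+WG)\,dt$ has $H^{1/2}_x$ norm $O(\|H\|_{4/3}+\theta\|G\|_2)$ for every $J\subseteq I$. Compose this with the free estimates and apply the Christ--Kiselev lemma \cite{CK}, which is available because $\frac43<2<4$.
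\end{proof}

\begin{proposition}[Local theory]\label{P:local}
Let $v$ be a solution on $I\ni t_0$ with $\|u\|_4\leq A$.

{\rm(i)} If $(\Box+1)\tilde u+\tilde u^3=F$ on $I$, $\|\tilde u\|_4\leq A$, and $\tilde v=\tilde u+i\jpn^{-1}\tilde u_t$, then
$$
\|v-\tilde v\|_{S(I)}\lesssim_A\|v(t_0)-\tilde v(t_0)\|_{H^{1/2}_x}+\|F\|_{4/3}.
$$

{\rm(ii)} If $s\geq\frac12$ and $v(t_0)\in H^s_x$, then $v\in C(I;H^s_x)$ and $\|v\|_{L^\infty_tH^s_x}\lesssim_{A,s}\|v(t_0)\|_{H^s_x}$. If $I=\R$, then $v$ scatters in $H^s_x$.
\end{proposition}

\begin{proof}
This is the standard argument; compare \cite[Section~3]{KSV}. Divide $I$ into $O_A(1)$ intervals on which the $L^4_{t,x}$ norms are small. On each, apply Lemma~\ref{L:Str} to $v-\tilde v$, or to $\jpn^{s-1/2}v$ together with the fractional product rule.
\end{proof}

As $H^{1/2}_x\subset L^4_x$, part (i) implies that solutions are unique.

\subsection{Frequency truncation}\label{SS:trunc}
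Let $u$ be a smooth solution. By Theorem~\ref{T:KSV} and Lemma~\ref{L:Str}, $\|v\|_{S(\R)}<\infty$. With $w_L(x):=L^2\jp{Lx}^{-10}$, we define
\begin{gather*}
U_L:=P_{\leq32L}u,\qquad V_L:=w_L*\bigl(U_L^2+L^{-2}(\partial_tU_L)^2\bigr),\\
b_L(t):=\int_{\R^2}|v_{>L}|^2\bigl(V_L+|v_{>L}|^2\bigr)\,dx,\qquad B_L:=\int_\R b_L(t)\,dt.
\end{gather*}
Note that $B_L\lesssim_L\|v\|_4^4<\infty$.

We have $V_L(x+y)\lesssim\jp{Ly}^{10}V_L(x)$. Call a multiplier \emph{$L$-local} if its kernel is a bounded multiple of the Dirac mass plus $O(L^2\jp{Lx}^{-20})$. Such operators are bounded on $L^p_x$, on $L^2(V_L\,dx)$, and on $L^1(V_L^{1/2}dx)$. Write
$$
u=\ell+h,\qquad \ell:=P_{\leq L}u,\qquad h:=u_{>L}.
$$
Reproducing a band-limited function by a Schwartz kernel and using Cauchy--Schwarz gives the weighted Bernstein inequality
\begin{equation}\label{E:Bern}
|\partial^\alpha\ell|+|\partial^\alpha U_L|\lesssim L^{|\alpha|}V_L^{1/2}\quad\text{for }|\alpha|\leq1.
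\end{equation}

\begin{lemma}[Truncation error]\label{L:trunc}
Let $F_L:=(\Box+1)U_L+U_L^3$. For $|\alpha|\leq1$,
\begin{equation}\label{E:source}
\|P_{\leq L}(F_L\,\partial^\alpha U_L)(t)\|_{L^1_x}\lesssim Lb_L(t).
\end{equation}
In particular, $|\frac d{dt}E(U_L)|\lesssim Lb_L$. On an interval $I$ with $\beta=\int_Ib_L$, we also have
\begin{equation}\label{E:Fdual}
\|F_L\|_{4/3}\lesssim\|U_L\|_4(\beta^{1/2})+\beta^{3/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $P=P_{\leq32L}$ and $h_1=Ph$, so that $U_L=\ell+h_1$. As $P\ell^3=\ell^3$, we have $F_L=3F'+F''$ with
$$
F':=\ell^2h_1-P(\ell^2h),\qquad F'':=3\ell h_1^2+h_1^3-P(3\ell h^2+h^3).
$$
H\"older's inequality now gives \eqref{E:Fdual}. By \eqref{E:Bern},
$$
\|F''\partial^\alpha U_L\|_{L^1_x}\lesssim L\|V_L^{1/2}F''\|_{L^1_x}\lesssim Lb_L .
$$
The function $L^{-1}\partial^\alpha h_1$ is an $L$-local multiplier applied to $\Re v_{>L}$ or $\Im v_{>L}$, so $\|F'\partial^\alpha h_1\|_{L^1_x}\lesssim Lb_L$ as well. Finally, $F'$ has Fourier support in $|\xi|\geq24L$, so $P_{\leq L}(F'\partial^\alpha\ell)=0$. This proves \eqref{E:source}. The energy bound follows from $\frac d{dt}E(U_L)=\int F_L\partial_tU_L\,dx$.
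\end{proof}

\section{An interaction Morawetz inequality}\label{S:Mor}

In this section, Greek indices are raised with $\eta=\operatorname{diag}(-1,1,1)$ and summed when repeated. We write $A\lessapprox B$ if $A\leq\Lambda^CB$ for an absolute constant $C$.

\begin{theorem}[Interaction Morawetz]\label{T:Mor}
Let $\Lambda\geq2$ and let $\varphi=(\varphi_1,\varphi_2)\in C^\infty(\R;H^\infty_x)$ be real, with spatial Fourier support in $|\xi|\leq\Lambda$. Suppose that $(\Box+1)\varphi_i+\eps_i\varphi_i^3=F_i$ with $\eps_i\in\{0,1\}$, and that
$$
\|\partial^\alpha\varphi\|_{L^\infty_tL^2_x}+\|P_{\leq1}(F\cdot\partial^\alpha\varphi)\|_1\leq\Lambda^2\quad\text{for }|\alpha|\leq1.
$$
Then
\begin{equation}\label{E:Mor}
\sum_{i,j}\iint_{\R^3\times\R^3}\frac{|\partial\varphi_i(X)\wedge\partial\varphi_j(Y)|^2}{\jp{X-Y}^4}\,dX\,dY+\sum_i\eps_i\|\varphi_i\|_6^6\lessapprox1.
\end{equation}
\end{theorem}

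\begin{proof}
By Bernstein, $\|\varphi\|_\infty\lessapprox1$. Multiplying $\varphi$ by a time cutoff with transitions of unit length preserves the hypotheses, with $\Lambda^C$ in place of $\Lambda^2$. So we may assume that $\varphi$ is compactly supported in time.

Let $m=|\varphi|^2$, $q=\sum\eps_i\varphi_i^4$, $g=F\cdot\varphi$, and $f^\nu=-F\cdot\partial^\nu\varphi$. Set
$$
\cL:=-\tfrac12\partial^\mu\varphi\cdot\partial_\mu\varphi-\tfrac12m-\tfrac14q,\qquad T^{\mu\nu}:=\partial^\mu\varphi\cdot\partial^\nu\varphi+\eta^{\mu\nu}\cL .
$$
The equation gives $\partial_\mu T^{\mu\nu}=f^\nu$ and
\begin{equation}\label{E:trace}
-\partial^\mu\varphi\cdot\partial_\mu\varphi=m+q+\tfrac12\Box m-g,\qquad\text{so that}\qquad\cL=\tfrac14q+\tfrac14\Box m-\tfrac12g.
\end{equation}
We will only convolve $f$ and $g$ with kernels whose Fourier support lies in $|k|\leq1$. They may therefore be replaced by $P_{\leq1}f$ and $P_{\leq1}g$. Put $h:=|P_{\leq1}f|+|P_{\leq1}g|$, so $\|h\|_1\lessapprox1$.

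Let $\psi$ be the convolution of $\jp X^{-4}$ with a radial Schwartz function that is non-negative and has Fourier support in $|k|\leq\frac12$, normalized so that $\int\psi=1$. Then $\psi\sim\jp X^{-4}$ and $|\partial^\alpha\psi|\lesssim\psi$. Since $\jp X^{-4}$ has Fourier transform $ce^{-|k|}$, we also have $|\partial^\alpha\hat\psi|\lesssim|k|^{-|\alpha|}$. Write $\psi_r=r^{-3}\psi(\cdot/r)$ and $A_r=\psi_r*A$, and define
\begin{align*}
D_r(X)&:=\sum_{i,j}\iint|\partial\varphi_i(Y)\wedge\partial\varphi_j(Y')|^2\psi_r(X-Y)\psi_r(X-Y')\,dY\,dY',\\
a_r&:=r\int_{\R^3}D_r+q_r\,(m+|\partial\varphi|^2)_r\,dX.
\end{align*}
Compact support in time gives $a_r\lesssim_\varphi r^{-2}$. Below, $R$ is dyadic and larger than an absolute constant.

\smallskip
\noindent\textbf{Step 1: One direction.}
Let $n$ range over a compact subset of the hyperboloid $\{n^\mu n_\mu=1\}$. Choose Lorentz coordinates $(t',x',y')$, with bounded coefficients, such that $\partial_{y'}=\partial_n$. Put $\tilde A(t',x'):=\int A_R\,dy'$ and
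$$
\jp{A,B}_n:=\iint\tilde A\tilde B\,dt'\,dx'=\int_{\R^3}\int_\R A_R(X)B_R(X+\sigma n)\,d\sigma\,dX.
$$
Let $e,p,\pi$ be $\tilde T^{00},\tilde T^{01},\tilde T^{11}$ in these coordinates. Then $|p|\leq e$, $e\in L^1(\R^2)$, and
$$
e_{t'}+p_{x'}=\tilde f^0,\qquad p_{t'}+\pi_{x'}=\tilde f^1 .
$$
Hence $\sup_{t'}\int e\,dx'\lessapprox1$, and so $\|e\|_{L^\infty}\lessapprox1$ by Bernstein. The Glimm functional obeys
$$
\frac d{dt'}\iint_{x_1<x_2}e(x_1)p(x_2)\,dx_1\,dx_2=\int(e\pi-p^2)\,dx'+O\bigl(\|e\|_{L^1_{x'}}\|\tilde f\|_{L^1_{x'}}\bigr).
$$
Therefore $\iint(e\pi-p^2)\,dt'dx'\lessapprox1$.

Let $\alpha$ and $\beta$ be the tildes of $|\varphi_{t'}|^2$ and $|\varphi_{x'}|^2$, and let $W=|\partial_n\varphi|^2+m+\frac12q$. Then $e=\alpha-\tilde\cL$, $\pi=\beta+\tilde\cL$, and $e-\pi=\tilde W$. Thus
$$
e\pi-p^2=(\alpha\beta-p^2)+\tilde\cL\tilde W+\tilde\cL^2.
$$
We discard the square and insert \eqref{E:trace}. As $0\leq\tilde W\leq2e$, we have $|\jp{g,W}_n|\lessapprox1$. Also $|\jp{\Box m,q}_n|\lesssim R^{-2}\jp{W,q}_n$. With $S^{\mu\nu}:=\partial^\mu\varphi\cdot\partial^\nu\varphi+\eta^{\mu\nu}m$, we obtain
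\begin{equation}\label{E:onedir}
\iint(\alpha\beta-p^2)\,dt'dx'+\tfrac18\jp{q,W}_n+\tfrac14\jp{\Box m,n_\mu n_\nu S^{\mu\nu}}_n\leq\Lambda^C.
\end{equation}

\smallskip
\noindent\textbf{Step 2: Averaging.}
Fix a smooth, non-negative, compactly supported density $d\lambda(n)$ on the hyperboloid that is positive on the circle $n^0=0$. By Lagrange's identity, the first term in \eqref{E:onedir} is
$$
\tfrac12\sum_{i,j}\int\det\bigl(\partial^\bullet\varphi_i(Y),\partial^\bullet\varphi_j(Y'),n\bigr)^2\psi_R(X-Y)\psi_R(X+\sigma n-Y')\,d\sigma\,dX\,dY\,dY',
$$
where $\partial^\bullet$ is the gradient with raised index. In this term and the next, keep only $0\leq\sigma\leq R$, for which $\psi_R(\cdot+\sigma n)\sim\psi_R$. As the support of $\lambda$ spans $\R^3$, integration in $n$ yields
\begin{equation}\label{E:avg}
c\,a_R+\cQ_R\leq\Lambda^C,\qquad\cQ_R:=\int\jp{\Box m,n_\mu n_\nu S^{\mu\nu}}_n\,d\lambda(n).
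\end{equation}
The term $\cQ_R$ has no evident sign. We will prove the following, with the supremum over dyadic $r$.

\begin{lemma}\label{L:Q}
We have $\cQ_R\geq-\Lambda^C\bigl(1+R^{-1}\sup_{r\geq R}a_r\bigr)$.
\end{lemma}

Given the lemma, take the supremum in \eqref{E:avg} over $R\geq R_0$, where $R_0$ is comparable to a large power of $\Lambda$. Since $\sup_{r\geq R_0}a_r$ is finite, it can be absorbed, and we get $a_{R_0}\lessapprox1$. Integrating out the centre $X$ in $a_{R_0}$ bounds the first term in \eqref{E:Mor}. It also bounds $\iint q(X)(m+|\partial\varphi|^2)(Y)\jp{X-Y}^{-4}$. By Bernstein in $x$ and Sobolev in $t$,
$$
m(X)\lessapprox\int(m+|\partial\varphi|^2)(Y)\jp{X-Y}^{-4}\,dY.
$$
Hence $\int qm\,dX\lessapprox1$, which bounds the second term.
\end{proof}

It remains to prove the lemma.

\begin{proof}[Proof of Lemma~\ref{L:Q}]
By Plancherel, for some $c>0$,
\begin{gather*}
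\cQ_R=c\int|\hat\psi(Rk)|^2(|\xi|^2-\tau^2)\,\hat m\,\overline{\hat S^{\mu\nu}}\,\cN_{\mu\nu}(k)\,dk,\\
\cN_{\mu\nu}(k):=\int n_\mu n_\nu\,\delta(k\cdot n)\,d\lambda(n).
\end{gather*}
For $k\neq0$, the plane $k\cdot n=0$ cuts the hyperboloid transversally, and it meets the circle $n^0=0$. So $\cN$ is smooth, even, homogeneous of degree $-1$, and positive semidefinite of rank exactly two. As the rank is constant, $\cN^{1/2}$ is smooth too.

Choose a real radial $\chi$, supported in $\frac12\leq|k|\leq2$, with $\sum\chi(rk)^2=1$ as $r$ runs over $2^{\mathbb Z}$. Define real kernels by $\hat\kappa^r_{i\mu}(k)=\hat\psi(Rk)\chi(rk)\cN^{1/2}_{i\mu}(rk)$. Then, for some $c'>0$,
\begin{equation}\label{E:Qsum}
\cQ_R=c'\sum_{r\geq R}r\int J_r\,dX,\qquad J_r:=\sum_i\partial^\gamma(\kappa^r_{i\mu}*m)\,\partial_\gamma(\kappa^r_{i\nu}*S^{\mu\nu}).
\end{equation}
We claim the pointwise bound
\begin{equation}\label{E:ptwise}
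J_r\geq-\Lambda^C\bigl[r^{-1}(D_r+m_rq_r+m_rh_r)+h_r^2\bigr].
\end{equation}
This implies the lemma, since $\|m_r\|_\infty\lessapprox r^{-2}$, $\|h_r\|_\infty\lessapprox r^{-3}$, and $\|h_r\|_1\lessapprox1$.

Below, $\kappa$ denotes any real kernel with $\hat\kappa=\zeta(r\,\cdot)$, where $\zeta$ is supported in $\frac12\leq|k|\leq2$ and $\|\zeta\|_{C^{10}}\lessapprox1$. Such kernels obey $|\kappa|\lessapprox\psi_r$. The kernels $\kappa^r_{i\mu}$, $r\partial\kappa$, and $(1+\frac14\Box)^{-1}\kappa$ are all of this type.

Fix $X$ and evaluate all averages there. Let $\alpha=(|\varphi_t|^2)_r$ and $\beta=(|\nabla\varphi|^2)_r$. Bernstein's inequality gives $\beta+q_r\lessapprox m_r$, and \eqref{E:trace} gives
$$
\alpha=\beta+m_r+q_r+O(r^{-2}m_r)-g_r,\qquad|g_r|\leq h_r.
$$
If $h_r\geq\frac14m_r$, then $|J_r|\lessapprox r^{-2}m_r(m_r+\alpha+\beta)\lessapprox r^{-2}m_rh_r$, and \eqref{E:ptwise} holds.

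Suppose instead that $h_r<\frac14m_r$. Then $\beta+\frac12m_r\leq\alpha\lessapprox m_r$. Define a velocity by $z_j:=-(\varphi_t\cdot\partial_j\varphi)_r/\alpha$. We have $|z|^2\leq\beta/\alpha$, so $(1-|z|^2)^{-1}\lessapprox1$. By Lagrange's identity,
$$
\alpha\sum_{j=1,2}\bigl(|\partial_j\varphi+z_j\varphi_t|^2\bigr)_r=\sum_{j=1,2}\Bigl[\alpha\,(|\partial_j\varphi|^2)_r-(\varphi_t\cdot\partial_j\varphi)_r^2\Bigr]\lesssim D_r.
$$
The vectors $\partial_j+z_j\partial_t$ span the $\eta$-orthogonal complement of $(1,z)$. Pass to a constant Lorentz frame $(\partial_0',\nabla')$ with $\partial_0'$ parallel to $(1,z)$. Its coefficients are $\lessapprox1$. For $\beta':=(|\nabla'\varphi|^2)_r$ we get $m_r\beta'\lessapprox D_r$, and also $\beta'+(|\partial_0'\varphi|^2)_r\lessapprox m_r$. Consequently
$$
\varrho:=(m_r\beta')^{1/2}+q_r+h_r\quad\text{obeys}\quad\beta'\lessapprox\varrho\quad\text{and}\quad\varrho^2\lessapprox D_r+m_rq_r+m_rh_r .
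$$

From $\nabla'm=2\varphi\cdot\nabla'\varphi$ we get $|\nabla'\kappa*m|\lessapprox\varrho$. The time derivative is smaller. In the new frame, \eqref{E:trace} shows that
$$
T^{00}=(1+\tfrac14\Box)m+|\nabla'\varphi|^2+\tfrac34q-\tfrac12g,\qquad T^{0j}=-\partial_0'\varphi\cdot\partial_j'\varphi .
$$
Convolving the identity $\partial_\mu T^{\mu0}=f^0$ with $(1+\frac14\Box)^{-1}\kappa$ yields
\begin{equation}\label{E:dtm}
|\partial_0'\kappa*m|\lessapprox r^{-1}\varrho+h_r.
\end{equation}
In particular, $|\partial\kappa*m|\lessapprox\varrho$ for every $\kappa$.

In the same frame, write $S=\operatorname{diag}(0,m,m)+S_1$. By \eqref{E:trace},
$$
S_1^{00}=|\nabla'\varphi|^2+q+\tfrac12\Box m-g,\qquad S_1^{0j}=-\partial'_0\varphi\cdot\partial'_j\varphi,\qquad S_1^{jl}=\partial'_j\varphi\cdot\partial'_l\varphi .
$$
Hence $|\partial\kappa*S_1|\lessapprox r^{-1}\varrho$; for the term $\Box m$, move $\Box$ onto the kernel and use the previous bound. The expression $J_r$ is a Lorentz contraction and may be computed in the new frame. The contribution of $S_1$ has size $\lessapprox r^{-1}\varrho^2$. The contribution of $\operatorname{diag}(0,m,m)$ is
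$$
\sum_i\sum_{j=1,2}\Bigl(|\nabla'\kappa^r_{ij}*m|^2-|\partial_0'\kappa^r_{ij}*m|^2\Bigr)\geq-\Lambda^C(r^{-2}\varrho^2+h_r^2),
$$
by \eqref{E:dtm}. This proves \eqref{E:ptwise}.
\end{proof}

For a symbol $b(k,l)$ on $\R^3\times\R^3$, let $b[f,g]$ be the corresponding bilinear spacetime multiplier, so that $1[f,g]=fg$.

\begin{corollary}\label{C:bil}
Assume the hypotheses of Theorem~\ref{T:Mor} and let $\Gamma\geq\Lambda$. Suppose $\|b\|_{C^{20}}\leq\Gamma$, and that $|k|,|l|\leq\Gamma$ and $|k\wedge l|\geq\Gamma^{-1}$ on the support of $b$. Then
$$
\bigl\|b[\varphi_i(\cdot+Y),\varphi_j]\bigr\|_2\leq\Gamma^C\jp Y^2 .
$$
\end{corollary}

\begin{proof}
Write $b=(k\wedge l)\cdot\tilde b$ with $\tilde b=b\,(k\wedge l)/|k\wedge l|^2$. The kernel of $\tilde b$ is $O(\Gamma^C\jp{(Z,Z')}^{-20})$. So the left side is at most
$$
\Gamma^C\int\jp{H-Y}^{-15}\|\partial\varphi_i(\cdot+H)\wedge\partial\varphi_j\|_2\,dH.
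$$
Now apply Cauchy--Schwarz and \eqref{E:Mor}.
\end{proof}

\section{Bilinear estimates from the energy flux}\label{S:flux}

In this section $u$ is a smooth solution and $M=KL$, where $K$ is a large dyadic constant fixed in the proof of Lemma~\ref{L:comm}. Given an interval $I$, let
$$
\cE\geq\sup_{t\in I}E(U_L(t))+L\int_Ib_L\,dt\qquad\text{and}\qquad\theta:=(\cE/M)^{1/2}\log(2L).
$$

\begin{proposition}\label{P:flux}
Let $g$ have Fourier support in $|\xi|\geq M$ and solve
$$
(i\partial_t-\jpn)g=\jpn^{-1}P_{>M}(H+V_L^{1/2}G)
$$
on $I\ni t_0$. Then
$$
\|g\|_{S(I)}+\theta^{-1}\|V_L^{1/2}g\|_2\lesssim\|g(t_0)\|_{H^{1/2}_x}+\|H\|_{4/3}+\theta\|G\|_2.
$$
\end{proposition}

No spacetime norm of the low frequencies appears in this estimate. For the proof we may assume that $I$ is compact. We abbreviate $U=U_L$.

For a unit vector $\omega$, write $x=\sigma\omega+y\omega^\perp$, with dual variables $(\xi_\sigma,\xi_y)$. Given a small constant $c$, define the sector
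$$
\Gamma_\omega:=\{|\xi|\geq M,\ |\xi_y|\leq c\,\xi_\sigma/L\}.
$$
We let $\omega$ run over $\sim L/c$ equally spaced directions. Fix a smooth angular partition of unity $\chi_\omega$ at scale $c/L$ whose restriction to $|\xi|\geq M$ is subordinate to these sectors.

Let $\rho\sim\jp\sigma^{-2}$ have integral one and Fourier support in $[-1,1]$, and put $\rho_L=L\rho(L\,\cdot)$. With $e$ the energy density of $U$ and convolutions taken in $\sigma$, define
\begin{align*}
a_\omega(t,\sigma)&:=\int_{-\infty}^\sigma\rho_L*\Bigl(\int e\,dy\Bigr)\,d\sigma',\\
\Phi_\omega(t,\sigma)&:=\tfrac12\,\rho_L*\int(U_t+U_\sigma)^2+U_y^2+U^2+\tfrac12U^4\,dy.
\end{align*}
Thus $\Phi_\omega$ is the smoothed energy flux through the null planes $\sigma-t=\text{const}$. We have $0\leq a_\omega\leq\cE$ and $\Phi_\omega(\sigma+\sigma')\lesssim\jp{L\sigma'}^2\Phi_\omega(\sigma)$. The energy identity and \eqref{E:source} give
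\begin{equation}\label{E:transport}
(\partial_t+\partial_\sigma)a_\omega=\Phi_\omega+O(Lb_L(t)).
\end{equation}
Now write $U_t=(U_t+U_\sigma)-U_\sigma$ and use that $U$ and $U_t$ have frequency $O(L)$. The weighted Bernstein inequality yields
\begin{equation}\label{E:fluxctrl}
\partial_\sigma a_\omega\lesssim L^2\Phi_\omega\qquad\text{and}\qquad\|U(\sigma,\cdot)\|_{H^1_y}^2+L^{-2}\|U_t(\sigma,\cdot)\|_{H^1_y}^2\lesssim\Phi_\omega(\sigma),
\end{equation}
with constants independent of $c$ and $K$.

\begin{lemma}[One sector]\label{L:comm}
Let $c$ be small and $K$ large. Suppose $g$ has Fourier support in $\Gamma_\omega$ and $(i\partial_t-\jpn)g=F$ on $I=[t_1,t_2]$. Then
$$
\iint\Phi_\omega|g|^2\lesssim\cE\sum_{i=1,2}\|g(t_i)\|_{L^2_x}^2+L\int_Ib_L\|g\|_{L^2_x}^2\,dt+C_1\Im\Bigl(\iint a_\omega g\bar F\Bigr),
$$
in the sense that the inequality holds with a fixed real constant $C_1$.
\end{lemma}

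\begin{proof}
Let $d(\xi)=\jp\xi-\xi_\sigma$, so that $(\partial_t+\partial_\sigma)g=-i\,d(D)g-iF$. Differentiate $\int a_\omega|g|^2\,dx$ in time and use \eqref{E:transport}. The lemma follows once we show that
\begin{equation}\label{E:comm}
\bigl|\jp{[d(D),a_\omega]g,g}\bigr|\lesssim(c^2+K^{-2})\int\Phi_\omega|g|^2\,dx,
\end{equation}
for this term can then be absorbed.

Take the Fourier transform in $y$, fix $\xi_y$, and put $A=\max\{M/4,\,L|\xi_y|/(2c)\}$. On $\Gamma_\omega$ we have $\xi_\sigma\geq2A$. Let $d_1(\xi_\sigma)$ be $\partial d/\partial\xi_\sigma$ times a smooth cutoff that equals $1$ for $\xi_\sigma\geq2A$ and $0$ for $\xi_\sigma\leq A$. We may replace $d$ by $-\int_{\xi_\sigma}^\infty d_1$, which agrees with it on $\Gamma_\omega$. Since
$$
|d_1^{(j)}|\lesssim_j(1+\xi_y^2)\xi_\sigma^{-2-j}\qquad\text{and}\qquad(1+\xi_y^2)A^{-2}\lesssim(c^2+K^{-2})L^{-2},
$$
we have $|\check d_1(\sigma)|\lesssim(c^2+K^{-2})L^{-2}A\jp{A\sigma}^{-10}$. Up to a constant, the commutator has kernel
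$$
\check d_1(\sigma-\sigma')\,\frac{a_\omega(\sigma)-a_\omega(\sigma')}{\sigma-\sigma'}.
$$
By \eqref{E:fluxctrl}, the quotient is $O\bigl(L^2\jp{L(\sigma-\sigma')}^2\Phi_\omega(\sigma)^{1/2}\Phi_\omega(\sigma')^{1/2}\bigr)$. As $A\geq L$, Schur's test gives \eqref{E:comm}.
\end{proof}

From now on $c$ and $K$ are fixed.

\begin{lemma}[Summing the sectors]\label{L:sum}
If each $g_\omega$ has Fourier support in $\Gamma_\omega$, then at each time
$$
\Bigl\|V_L^{1/2}\sum_\omega g_\omega\Bigr\|_{L^2_x}^2\lesssim\log^2(2L)\sum_\omega\int\Phi_\omega|g_\omega|^2\,dx.
$$
\end{lemma}

\begin{proof}
It suffices to prove this with $V_L^{1/2}$ replaced by a translate $W$ of $U$ or $L^{-1}U_t$ by a vector $x_0$, allowing a loss $\jp{Lx_0}^2$; we can then integrate against $w_L(x_0)$.

For each $\omega$, let $W=\sum_\mu W^\omega_\mu$ be the inhomogeneous Littlewood--Paley decomposition in the variable $y$, with $1\leq\mu\lesssim L$. By \eqref{E:fluxctrl} and Bernstein,
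$$
\|W^\omega_\mu(\sigma,\cdot)\|_{L^\infty_y}^2\lesssim\mu^{-1}\jp{Lx_0}^2\Phi_\omega(\sigma).
$$
The Fourier support of $W^\omega_\mu g_\omega$ lies within an angle $O(\mu/M+1/L)$ of $\omega$. For fixed $\mu$, these supports overlap at most $O(\mu)$ times. Therefore
$$
\Bigl\|\sum_\omega W^\omega_\mu g_\omega\Bigr\|_{L^2_x}^2\lesssim\jp{Lx_0}^2\sum_\omega\int\Phi_\omega|g_\omega|^2\,dx .
$$
There are $O(\log2L)$ values of $\mu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:flux}]
Put $g_\omega=\chi_\omega(D)g$ and $\|g\|_Y^2=\sum_\omega\iint\Phi_\omega|g_\omega|^2$. For a free solution, the two lemmas give $\|g\|_Y^2\lesssim(\cE/M)\|g(t_0)\|_{H^{1/2}_x}^2$, and hence
$$
\|V_L^{1/2}g\|_2\lesssim\theta\|g(t_0)\|_{H^{1/2}_x}.
$$
So Lemma~\ref{L:Str} applies with $W=V_L^{1/2}$ and $P=P_{>M}$. It gives all that is claimed, except the bound $\|V_L^{1/2}g\|_2\lesssim\theta^2\|G\|_2$ when $g(t_0)=0$ and $H=0$.

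In that case we already know $\|g\|_{L^\infty_tL^2_x}^2\lesssim M^{-1}\theta^2\|G\|_2^2$. Let $Q_\omega=\chi_\omega(D)\jpn^{-1}P_{>M}$. Summing Lemma~\ref{L:comm} over $\omega$ gives
$$
\|g\|_Y^2\lesssim\frac\cE M\theta^2\|G\|_2^2+\|G\|_2\Bigl\|V_L^{1/2}\sum_\omega Q_\omega(a_\omega g_\omega)\Bigr\|_2.
$$
For fixed $\xi_y$, the symbol of $Q_\omega$ is of order $-1$ in $\xi_\sigma$, uniformly, and is supported in $\xi_\sigma\geq M/2$. Hence $Q_\omega$ has norm $O(M^{-1})$ on $L^2(\Phi_\omega\,dx)$. By Lemma~\ref{L:sum}, the last norm above is $O(\log(2L)\,\cE M^{-1}\|g\|_Y)$. Thus $\|g\|_Y\lesssim(\cE/M)^{1/2}\theta\|G\|_2$, and Lemma~\ref{L:sum} finishes the proof.
\end{proof}

We apply this to $v_{>M}$. With $u=\ell+h$ as in subsection~\ref{SS:trunc}, we have $P_{>M}\ell^3=0$. By \eqref{E:Bern}, $u^3-\ell^3=h^3+V_L^{1/2}G$ with $|G|\lesssim V_L^{1/2}|h|+h^2$. So, with $\beta=\int_Ib_L$,
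\begin{equation}\label{E:high}
\|v_{>M}\|_{S(I)}+\theta^{-1}\|V_L^{1/2}v_{>M}\|_2\lesssim\|v_{>M}(t_0)\|_{H^{1/2}_x}+\beta^{3/4}+\theta\beta^{1/2}.
\end{equation}

\begin{corollary}[Recursion]\label{C:rec}
Suppose that $0<\delta\leq1$, $\delta\log^4(2L)\leq1$, and
$$
L^{-1}E(U_L(t))+\|v_{>KL}(t)\|_{H^{1/2}_x}^2\lesssim\delta\quad\text{for all }t\in\R.
$$
Then $B_{KL}\lesssim\delta^{1/2}B_L+\delta^{3/2}$.
\end{corollary}

\begin{proof}
Divide $\R$ into at most $1+B_L/\delta$ intervals $I$ with $\beta\leq\delta$. On each we may take $\theta^2\lesssim\delta^{1/2}$, so \eqref{E:high} gives $\|v_{>M}\|_4^2\lesssim\delta$ and $\|V_L^{1/2}v_{>M}\|_2^2\lesssim\delta^{3/2}$.

Next, $U_M=U_L+(P_{\leq32M}-P_{\leq32L})h$ and $w_M*w_L\lesssim w_L$. Hence $V_M\lesssim V_L+V'$ with $\|V'\|_2\lesssim\|v_{>L}\|_4^2\leq\delta^{1/2}$. It follows that $\int_Ib_M\lesssim\delta^{3/2}$. Now sum over $I$.
\end{proof}

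\section{A polynomial bound}\label{S:base}

This section provides the starting value for the recursion.

\begin{proposition}\label{P:base}
There are absolute constants $\delta_*>0$ and $C_*$ with the following property. Let $N$ be large, $N^{1/2}\leq N_0\leq N/2$, and $N^{-1}\leq\delta\leq\delta_*$. If a smooth solution obeys $B_N\leq1$ and
$$
N_0^{-1}E(U_N(t))+\|v_{>N}(t)\|_{H^{1/2}_x}^2\leq\delta\quad\text{for all }t\in\R,
$$
then $B_{N_0}+\|U_N\|_6\leq N^{C_*}$.
\end{proposition}

We first record two facts about the mass shell. For $0<\gamma\leq1$, let $\varrho=\gamma^2N^{-6}$ and
$$
\Sigma:=\{(\tau,\xi):|\xi|\leq128N,\ |\tau^2-\jp\xi^2|\leq2\varrho\}.
$$

\begin{lemma}\label{L:shell}
Let $N$ be large and let $k_i=(\tau_i,\xi_i)\in\Sigma$.

{\rm(i)} If $|\xi_2|\geq|\xi_1|+\gamma$, then $|k_1\wedge k_2|\geq\varrho$.

{\rm(ii)} If $|k_2\wedge k_3|\leq2\varrho$ and $(\tau,\xi)=k_1+k_2+k_3$ obeys $|\xi|\geq|\xi_1|+\gamma$, then $|\tau^2-\jp\xi^2|\gtrsim\gamma^2N^{-2}$.
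\end{lemma}

\begin{proof}
Each $k_i$ equals $\pm p_i+O(\varrho)$, where $p_i=(\jp{\zeta_i},\zeta_i)$ and $\zeta_i=\pm\xi_i$. Write $[\cdot,\cdot]$ for the bilinear form $\tau\tau'-\xi\cdot\xi'$. As $1-|\nabla\jp\zeta|^2=\jp\zeta^{-2}$,
\begin{gather*}
[p_i,p_j]-1=\tfrac12\bigl(|\zeta_i-\zeta_j|^2-(\jp{\zeta_i}-\jp{\zeta_j})^2\bigr)\gtrsim N^{-2}|\zeta_i-\zeta_j|^2,\\
|p_i\wedge p_j|^2\geq[p_i,p_j]^2-1\gtrsim N^{-2}|\zeta_i-\zeta_j|^2.
\end{gather*}
This gives (i).

In (ii) we get $|\zeta_2-\zeta_3|\lesssim N^2\varrho$, so $k_2+k_3$ lies within $O(N^2\varrho)$ of $0$ or $\pm2p_2$. The first option contradicts $|\xi|\geq|\xi_1|+\gamma$. Thus $(\tau,\xi)=\pm p+O(N^2\varrho)$ with $p=p_1\pm2p_2$, and $[p,p]=5\pm4[p_1,p_2]$. For the plus sign, $[p,p]\geq9$. For the minus sign, $|\zeta_1-2\zeta_2|\leq|\zeta_1|+2|\zeta_1-\zeta_2|$ forces $|\zeta_1-\zeta_2|\geq\gamma/4$, and so $1-[p,p]\gtrsim\gamma^2N^{-2}$. Replacing $p$ by $(\tau,\xi)$ costs only $O(N^3\varrho)$.
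\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:base}]
Let $U=U_N$ and $Z=P_{\leq32N}v$. We will use a sequence of frequency cutoffs indexed by $j\geq0$. In this proof, $A\lessapprox B$ means $A\leq(2^jN)^CB$ with $C$ absolute.

\smallskip
\noindent\textbf{Step 1: Consequences of the Morawetz inequality.}
By \eqref{E:source}, Theorem~\ref{T:Mor} applies with $\Lambda=64N$ and $\varphi_1=U$. For $\varphi_2$ we may take any real free wave of frequency at most $64N$ with bounded $H^{1/2}_x\times H^{-1/2}_x$ norm. In particular, $\|U\|_p\lessapprox1$ for $6\leq p\leq\infty$.

With $h_2=u_{>32N}$, we have
\begin{equation}\label{E:u3}
u^3=U^3+UG_0+h_2^3,\qquad G_0:=3Uh_2+3h_2^2,
\end{equation}
and $\|G_0\|_2+\|h_2\|_4\lesssim1$ because $B_N\leq1$. Also $\|h_2\|_{L^\infty_tL^4_x}\lesssim1$ by Sobolev embedding. So Bernstein's inequality gives $\|(\Box+1)U\|_2=\|P_{\leq32N}u^3\|_2\lessapprox1$.

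Take $\gamma=4^{-j}$ in Lemma~\ref{L:shell}. Let $\Pi$ be the spacetime multiplier with symbol $\phi((\tau^2-\jp\xi^2)/\varrho)\,\phi(\xi/64N)$, which is supported in $\Sigma$. Write $f^\natural=\Pi f$ and $f^\flat=f-f^\natural$. Dividing by the symbol of $\Box+1$ gives $\|U^\flat\|_{H^2(\R^3)}\lessapprox1$. Hence
\begin{equation}\label{E:flat}
\|U^\flat\|_p+\|\partial_tU^\flat\|_p\lessapprox1\quad\text{for }2\leq p\leq\infty.
\end{equation}

\smallskip
\noindent\textbf{Step 2: Decomposing the nonlinearity.}
Let $r_j=(1+2^{-j})N_0/8$. Let $P_j$ be a smooth radial multiplier, with values in $[0,1]$, equal to $0$ for $|\xi|\leq r_{2j+1}$ and to $1$ for $|\xi|\geq r_{2j}$. The supports of $P_j$ and $1-P_{j+1}$ are radially separated by at least $\gamma$. Put
$$
Z_j=P_jZ,\qquad S_j=\|Z_j\|_4^4,\qquad U_+=P_{j+1}U=\Re Z_{j+1},\qquad U_-=U-U_+.
$$
By hypothesis, $\|Z_j\|_{L^\infty_tH^{1/2}_x}^2\lesssim\delta$ uniformly in $j$. By Lemma~\ref{L:Str} and Theorem~\ref{T:KSV}, $\sup_jS_j<\infty$. Our aim is to show that
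\begin{equation}\label{E:DG}
S_j\leq C\delta S_{j+1}+(2^jN)^C,
\end{equation}
with $C$ absolute. For $\delta_*$ small, iterating \eqref{E:DG} gives $S_0\leq N^{C}$.

With $\Omega=U^2+UU_++U_+^2$, we have
$$
U^3+UG_0=U_+^3+U_+G_0+U_-(\Omega+G_0).
$$
In the last term, replace each factor $U$ or $U_\pm$ that is displayed or occurs in $\Omega$ by its $\natural$ part. By \eqref{E:flat}, the error is $\lessapprox1$ in $L^{4/3}_{t,x}$: use H\"older with exponents $(2,8,8)$, or $(4,2)$ for the term containing $G_0$.

The modified $\Omega$ has the form $b[U,U]$ with $b$ supported in $\Sigma\times\Sigma$. Split it smoothly as $\Omega_1+\Omega_2$, where the two symbols are supported in $|k\wedge l|\geq\varrho$ and $|k\wedge l|\leq2\varrho$, respectively. Corollary~\ref{C:bil} gives $\|\Omega_1\|_2\lessapprox1$. The kernel defining $\Omega_2$ has $L^1$ norm $\lessapprox1$, so $\|\Omega_2\|_3\lessapprox\|U\|_6^2\lessapprox1$.

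Let $P=P_jP_{\leq32N}$. Then $\|P(U_-^\natural\Omega_2)\|_2\lessapprox1$. By Lemma~\ref{L:shell}(ii), this function has spacetime Fourier support where $|\tau^2-\jp\xi^2|\gtrsim\gamma^2N^{-2}$ and $|k|\lesssim N$. Dividing by the symbol, we find $\Theta$ with
$$
(i\partial_t-\jpn)\Theta=\jpn^{-1}P(U_-^\natural\Omega_2)\qquad\text{and}\qquad\|\Theta\|_4+\|\Theta\|_{L^2_tH^{1/2}_x}\lessapprox1.
$$
Combining all this with \eqref{E:u3},
\begin{equation}\label{E:Zj}
(i\partial_t-\jpn)(Z_j-\Theta)=\jpn^{-1}P\bigl(U_+^3+U_+G_0+H+U_-^\natural G_1\bigr),
\end{equation}
where $G_1=\Omega_1+G_0$ and $\|H\|_{4/3}+\|G_1\|_2\lessapprox1$.

\smallskip
\noindent\textbf{Step 3: Proof of \eqref{E:DG}.}
Apply Corollary~\ref{C:bil} and Lemma~\ref{L:shell}(i), with $\varphi_2$ the real or imaginary part of $P_{\leq32N}e^{-it\jpn}f$. This shows that \eqref{E:Whyp} holds with $W=U_-^\natural$ and some $\theta_j\lessapprox1$.

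Divide $\R$ into $O(S_{j+1}/\delta+(2^jN)^C)$ intervals $I$, on each of which $\|U_+\|_4^4\leq\delta$ and
$$
\|G_0\|_2+\|H\|_{4/3}+\theta_j\|G_1\|_2+\|\Theta\|_4+\|\Theta\|_{L^2_tH^{1/2}_x}\leq\delta^{1/2}.
$$
We claim that $\|Z_j\|_4\lesssim\delta^{1/2}$ on each $I$. If $|I|\leq1$, this follows from Sobolev embedding. If $|I|>1$, choose $t_0\in I$ with $\|\Theta(t_0)\|_{H^{1/2}_x}\leq\delta^{1/2}$ and apply Lemma~\ref{L:Str} to \eqref{E:Zj}. Summing fourth powers over $I$ gives \eqref{E:DG}.

\smallskip
\noindent\textbf{Step 4: Conclusion.}
Now take $j=0$. We have $v_{>N_0}=P_{>N_0}Z_0+v_{>32N}$, and so $\|v_{>N_0}\|_4\lessapprox1$. As $V_{N_0}\lessapprox V_N$ and $B_N\leq1$, we also have $\|V_{N_0}^{1/2}v_{>32N}\|_2\lessapprox1$. It remains to show that
$$
\|W(\cdot-y)\,P_{>N_0}Z\|_2\lessapprox\jp y^2\quad\text{for }W=U_{N_0}\text{ and }W=\partial_tU_{N_0},
$$
since the square of this can be integrated against $w_{N_0}(y)$.

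For the part $P_0W$, both factors are controlled in $L^4_{t,x}$ by $S_0$. The part $(1-P_0)W$ has frequency at most $N_0/4$, while $P_{>N_0}Z$ has frequency at least $N_0$. Both are spatial multipliers applied to $U$ and $U_t$. Split $U=U^\natural+U^\flat$. Products containing a $\flat$ factor are bounded by \eqref{E:flat} and H\"older with exponents $(2,\infty)$. The product of the $\natural$ parts is bounded by Corollary~\ref{C:bil} and Lemma~\ref{L:shell}(i).
\end{proof}

\section{Spacetime bounds}\label{S:proof}

We can now close the argument for smooth solutions.

\begin{proposition}[A priori bound]\label{P:apriori}
There are absolute constants $a_0$ and $N_*$ with the following property. Let $N\geq N_*$ and $\delta=e^{-a_0\sqrt{\log N}}$. For a smooth solution, put
$$
\mathcal D(t):=N^{-1}E(U_N(t))+\|v_{>N}(t)\|_{H^{1/2}_x}^2.
$$
If $\mathcal D(0)\leq\delta^2$, then
$$
\|v\|_{L^\infty_tH^{1/2}_x}+\|u\|_6\leq N^C\qquad\text{and}\qquad\|u\|_4\leq C(N).
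$$
\end{proposition}

\begin{proof}
Take $a_0^2=80(C_*+1)\log K$, and then $N_*$ large. We first prove that
\begin{equation}\label{E:boot}
\sup_{t\in\R}\mathcal D(t)\leq\delta\qquad\text{and}\qquad B_N\leq\delta.
\end{equation}
The data $\lambda v(0)$, $0\leq\lambda\leq1$, all obey the hypothesis. By Theorem~\ref{T:KSV} and Proposition~\ref{P:local}(i), the corresponding solutions depend continuously on $\lambda$ in $S(\R)$. Both quantities in \eqref{E:boot} are therefore continuous in $\lambda$, and they vanish at $\lambda=0$. So it suffices to assume \eqref{E:boot} and improve $\delta$ to $\delta/2$.

Let $J=\lfloor\log(1/\delta)/(10\log K)\rfloor$, $N_0=K^{-J}N$, and $\delta_1=\delta^{9/10}$. Then $N_0\geq\delta^{1/10}N$, so $E(U_N)\leq\delta_1N_0$. Proposition~\ref{P:base}, with parameter $2\delta_1$, gives $B_{N_0}\leq N^{C_*}$.

For $N_0\leq L\leq N/K$, we have $E(U_L)\lesssim E(U_N)\leq\delta_1L$ and
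$$
\|v_{>KL}\|_{H^{1/2}_x}^2\lesssim L^{-1}E(U_N)+\|v_{>N}\|_{H^{1/2}_x}^2\lesssim\delta_1.
$$
So Corollary~\ref{C:rec} applies, and for $N$ large it gives $B_{KL}\leq\delta^{1/4}B_L+C\delta_1^{3/2}$. Our choice of $a_0$ ensures that
$$
\delta^{(J-1)/4}\leq\exp\Bigl(-\frac{\log^2(1/\delta)}{80\log K}\Bigr)=N^{-C_*-1}.
$$
Iterating from $N_0$, we conclude that
$$
B_{N/K}+B_N\lesssim N^{-1}+\delta_1^{3/2}\lesssim\delta^{27/20}.
$$
Lemma~\ref{L:trunc} now gives $N^{-1}E(U_N(t))\lesssim\delta^2+\delta^{27/20}$ for all $t$. Next apply \eqref{E:high} with $L=N/K$ and $I=\R$, for which $\theta\leq1$. This gives $\|v_{>N}\|_{S(\R)}^2\lesssim\delta^{27/20}$. For $N$ large we have improved \eqref{E:boot}, which is thus proved.

The bounds in $L^\infty_tH^{1/2}_x$ and $L^6_{t,x}$ follow from \eqref{E:boot}, the bound on $v_{>N}$, and Proposition~\ref{P:base}. It remains to bound $U_N$ in $L^4_{t,x}$.

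Divide $\R$ into $O(1/\beta)$ intervals $I$ with $\int_Ib_N\leq\beta$, where $\beta=\beta(N)$ is small. Fix $t_0\in I$ and let $u'$ be the solution with the same data as $U_N$ at time $t_0$. Its energy is at most $N$, so $\|u'\|_4\leq C_{\rm en}(N)$ by Theorem~\ref{T:KSV}. Consider a subinterval containing $t_0$ on which $\|U_N\|_4\leq C_{\rm en}(N)+2$. There \eqref{E:Fdual} and Proposition~\ref{P:local}(i) give $\|U_N-u'\|_4\leq1$, provided $\beta$ is small enough. By continuity, $\|U_N\|_4\leq C_{\rm en}(N)+1$ on $I$. Summing over $I$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:main} and~\ref{T:endpoint}]
Take $a=3a_0$, and suppose first that the data are smooth. Under the hypothesis of Theorem~\ref{T:endpoint}, Sobolev embedding and Plancherel give
$$
\mathcal D(0)\lesssim\delta^3A^2+N^{-1}A^4.
$$
This is at most $\delta^2$ for some $N=N(A)$. Under the hypothesis of Theorem~\ref{T:main}, with $s'=\min\{s,1\}$,
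$$
\mathcal D(0)\lesssim N^{1-2s'}A^2+N^{-1}A^4.
$$
Since $\delta\gtrsim_\eps N^{-\eps}$ for every $\eps>0$, this is at most $\delta^2$ for some $N\lesssim_s(1+A)^{C(s)}$. In both cases Proposition~\ref{P:apriori} applies.

For general data, the solutions with data $P_{\leq n}v(0)$ obey these bounds uniformly in $n$. By Proposition~\ref{P:local}(i) they converge in $S(\R)$ to a global solution, which inherits the bounds and is unique. Proposition~\ref{P:local}(ii) supplies the $H^s_x$ bound in \eqref{E:main} and scattering.
\end{proof}

\section{Failure below $H^{1/2}_x$}\label{S:fail}

\begin{proof}[Proof of Theorem~\ref{T:fail}]
Fix a non-zero Schwartz function $f$. Let $f_\nu$ be the initial data of the free wave obtained from $e^{-it\jpn}f$ by the Lorentz boost with momentum parameter $\nu\in\R^2$. The norm $\|\Re e^{-it\jpn}f_\nu\|_4$ is positive and independent of $\nu$. By \cite[Lemma~2.4]{KSV},
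$$
\|f_\nu\|_{H^s_x}^2=\int\bigl(\jp\nu\jp\xi-\nu\cdot\xi\bigr)^{2s-1}\jp\xi\,|\hat f(\xi)|^2\,d\xi,
$$
for a suitable orientation of $\nu$. This is independent of $\nu$ when $s=\frac12$. When $s<\frac12$, it tends to zero as $|\nu|\to\infty$, by dominated convergence.

By Lemma~\ref{L:Str}, the solution with data $\eps f_\nu$ differs from the free evolution by $O(\eps^3)$ in $L^4_{t,x}$. Fixing $\eps$ small, we get $\|u\|_4\geq2c_0>0$ uniformly in $\nu$.

Given $n$, choose $\nu$ with $\|\eps f_\nu\|_{H^s_x}<n^{-2}$. Approximate the data in $H^1_x\times L^2_x$ and use Proposition~\ref{P:local}(i). This produces $C_c^\infty$ data $(u(0),u_t(0))$ of $H^s_x\times H^{s-1}_x$ norm less than $n^{-2}$, whose solution obeys $\|u\|_{L^4_{t,x}([-T,T]\times\R^2)}\geq c_0$ for some $T$. Now add $n$ widely separated translates of these data. By finite speed of propagation, the resulting solution $u_n$ is the sum of the disjointly supported translates of $u$ for $|t|\leq T$. Hence $\|u_n\|_4^4\geq nc_0^4$, while $\|v_n(0)\|_{H^s_x}\leq n^{-1}$.
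\end{proof}

\end{document}
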